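\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hTr}{hTr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Cusp}{Cusp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hc}{hc}
\newcommand{\Ch}{\mathit{Ch}}
\newcommand{\id}{\mathrm{id}}
\def\CC{\mathbb C}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
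\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cT{\mathcal T}\def\cV{\mathcal V}\def\cZ{\mathcal Z}
\def\fh{\mathfrak h}\def\fz{\mathfrak z}\def\fg{\mathfrak g}\def\fp{\mathfrak p}
\def\ot{\otimes}

\begin{document}

\title{The character theory of a finite Coxeter group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ben-Zvi and Nadler identified the center and trace of the Hecke category of a reductive group with unipotent character sheaves. We calculate the center and trace of the Hecke category of Soergel bimodules for every finite Coxeter group, including the groups $H_3$, $H_4$ and $I_2(m)$, which in general come from no reductive group. The answer is a direct sum of blocks indexed by cuspidal objects, and each block is the category of modules over the smash product of a relative Weyl group with an algebra of differential forms. The indecomposable summands of traces of Soergel bimodules correspond to the simple objects in the Drinfeld centers of Lusztig's asymptotic categories. In particular, the formality conjecture of Gorsky, Hogancamp and Wedrich holds for all finite Coxeter groups.
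\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The unipotent representation theory of a reductive group $G$ depends only on its Weyl group. Lusztig observed that its numerical invariants, such as degrees, Harish Chandra series and Fourier matrices, have convincing counterparts for all finite Coxeter groups \cite{L93, Mal}. In the non-crystallographic types these counterparts were found by calculation, since there is no group whose representations or sheaves they could count.

In another direction, Ben-Zvi and Nadler \cite[Theorem 1.8]{BN} proved that the Hecke category of $G$ is a Calabi-Yau monoidal category whose center and trace are both equivalent to unipotent character sheaves. Thus character sheaves can be recovered from the Hecke category alone. The Hecke category, in the form of Soergel bimodules, exists for every Coxeter group.

Our aim is to extend their theorem to all finite Coxeter groups. With no geometry available, the identification with sheaves on $G$ must be replaced by a direct calculation. We carry this out, and find the structure familiar from Lusztig's theory: a partition into families, a partition into Harish Chandra series, and a generalized Springer decomposition of the entire dg category.

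We state the results and compare them with earlier work in Section~\ref{intro results}. We describe the methods in Section~\ref{intro tools}, and what remains open in Section~\ref{intro further}.

\medskip
{\em Notation and conventions.}
We fix a finite Coxeter system $(W,S)$ acting as a reflection group on a Euclidean space with complexification $\fh$. Roots have length one. We set $R=\cO(\fh)$, with $\fh^*$ in degree $2$. For $I\subset S$, we write $W_I$ for the parabolic subgroup, $w_I$ for its longest element, and $W^I$ for the minimal length representatives of $W/W_I$. We write $\fz_I=\fh^{W_I}$ and $\fh_I=\fz_I^\perp$, and call $\fh$ {\em essential} if $\fz_S=0$. The group
$$N_I=\{w\in W^I \mid wIw^{-1}=I\}\simeq N_W(W_I)/W_I$$
permutes the simple roots of $I$ and acts faithfully on $\fz_I$.

Let $\cV$ be the dg category of complexes of graded $\CC$-vector spaces, with grading shift $(1)$ and cohomological shift $[1]$. An unqualified ``shift'' is a grading shift. Our dg categories are presentable $\cV$-modules, functors between them are $\cV$-linear, and $\Hom$ takes values in $\cV$. A complex is {\em connective} if its cohomology lies in degrees $\leq 0$. In an additive category with a shift, $\hom$ denotes morphisms of degree zero. Monoidal products are written as juxtaposition. Finally, we set
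$$\Omega_I=\Sym(\fz_I^*\oplus \fz_I^*[1]),$$
with zero differential and generators of (internal, cohomological) bidegrees $(2,0)$ and $(2,-1)$.

\subsection{Centers of Hecke categories}\label{intro results}

\subsubsection{Hecke categories and character sheaves}
Let $\cB$ be the monoidal category of Soergel bimodules over $R$.

\begin{definition}
The Hecke category $\cH_W=\Mod(\cB)$ is the ind-completion of the dg category of bounded complexes of Soergel bimodules. Its center is
$$\Ch_W=\cZ(\cH_W)=\End_{\cH_W\ot\cH_W^{op}}(\cH_W).$$
We write $\hc:\Ch_W\to\cH_W$ for evaluation at the unit, and $\ch$ for its left adjoint.
\end{definition}

For $I\subset S$, the Hecke category $\cH_I$ of $(W_I,\fh)$ is a full subcategory of $\cH_W$.

\begin{definition}
A character sheaf is an indecomposable summand of $\ch(B)$ for some $B\in\cB$. An object $F\in \Ch_W$ is cuspidal if $\Hom(\ch X,F)=0$ for all $X\in\cH_I$ and all $I\subsetneq S$. We write $\Cusp(W)$ for the set of cuspidal character sheaves, up to isomorphism and shift, when $\fh$ is essential.
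\end{definition}

When $W$ is the Weyl group of $G$, the category $\cH_W$ is the graded form of the Hecke category of \cite{BN}. In that case Ho and Li \cite{HL} identified $\Ch_W$ with graded unipotent character sheaves on $G$.

\subsubsection{Prelude: finite groups of Lie type}
Recall the two classifications of the unipotent characters of a split group $G(\mathbb F_q)$.

\medskip
1) They fall into Harish Chandra series, indexed by a subset $I\subset S$ and a cuspidal unipotent character of the Levi subgroup of type $I$. The members of a series correspond to the irreducible representations of $N_I$ \cite{L84}.

\medskip
2) They fall into families, indexed by the two-sided cells $c\subset W$. The members of a family correspond to the simple objects in the Drinfeld center of the asymptotic category $\cA_c$ \cite{L15b}.

\medskip
The multifusion category $\cA_c$ is defined for every finite Coxeter group \cite{L14,EW2}. We recall it in Section~\ref{cells}.

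\subsubsection{Results}

\begin{theorem}\label{main}
Let $W$ be any finite Coxeter group.

1) (Proposition~\ref{CY}) The Hecke category $\cH_W$ is rigid, pivotal and Calabi-Yau. Its trace is equivalent to its center $\Ch_W$.

2) (Theorems~\ref{blocks}, \ref{untwist}) There is an equivalence of dg categories
$$\Ch_W\ \simeq\ \bigoplus_{I\subset S}\ \bigoplus_{C\in\Cusp(W_I)}\Mod(\Omega_I\rtimes N_I).$$
Each group $N_I$ that occurs is a Coxeter group. Up to shift, the character sheaves in the block of $(I,C)$ are the projective modules attached to the irreducible representations of $N_I$.

3) (Theorem~\ref{classification}) Character sheaves, up to shift, are in bijection with
$$\coprod_c\ \Irr\cZ(\cA_c),$$
where $c$ runs over the two-sided cells of $W$.
\end{theorem}

Comparing parts 2) and 3) determines the number of blocks (Theorem~\ref{untwist}).

\begin{example}
For the essential representations, we have
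\begin{align*}
\Ch_{I_2(m)}&\simeq \Mod(\Omega_\emptyset\rtimes W)\oplus\cV^{\oplus\lfloor (m-2)^2/4\rfloor},\\
\Ch_{H_3}&\simeq \Mod(\Omega_\emptyset\rtimes W)\oplus\Mod(\Omega_{I_2(5)}\rtimes \mathbb Z/2)^{\oplus 2}\oplus\cV^{\oplus 2}.
\end{align*}
\end{example}

The endomorphism algebra of $\ch(1)$ is the Hochschild chain complex of $\cB$. Gorsky, Hogancamp and Wedrich calculated its cohomology and conjectured that it is formal \cite[Conjecture 1.7]{GHW}. The block $I=\emptyset$ gives the following.

\begin{cor}\label{formal cor}
For every finite Coxeter group, the dg algebra of Hochschild chains of $\cB$ is quasi-isomorphic to $\Omega_\emptyset\rtimes W$.
\end{cor}

\begin{remark}
Part 1) of Theorem~\ref{main} follows quickly from the formalism of \cite{BN}. The substance lies in parts 2) and 3).

For Weyl groups, these have geometric antecedents. The block decomposition of the dg category of character sheaves is due to Li \cite{Li1,Li2}, and rests on Lusztig's generalized Springer correspondence. Ho and Li \cite{HL} deduced Corollary~\ref{formal cor} for Weyl groups from Li's transcendental argument. The classification by the centers $\cZ(\cA_c)$ is due to Bezrukavnikov, Finkelberg and Ostrik \cite{BFO} and Lusztig \cite{L15a}. Other extensions of the theorem of \cite{BN}, such as \cite{BGO,BITV}, also work with a reductive group. The algebraic approach of \cite{GHW} describes the whole trace in type $A$, up to formality.

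To our knowledge, parts 2) and 3) and Corollary~\ref{formal cor} are new for every non-crystallographic group. Lusztig \cite[Section 10]{L15a} proposed the $\cZ(\cA_c)$ as the categories of unipotent character sheaves for such groups. Rogel and Thiel \cite{RT} calculated many of them, and suggested that the center of the Hecke category should be the untruncated object behind them. Theorem~\ref{main} confirms this suggestion.
\end{remark}

\subsection{Substitutes for geometry}\label{intro tools}
The geometric theory relies on the decomposition theorem and on the cleanness of cuspidal sheaves. We use three other ingredients.

The first is a Mackey formula, obtained from the Bruhat filtration of $\cH_W$ by Rouquier complexes. It extends the calculation of Hochschild homology in \cite{GHW}.

The second is a duality $\Hom(F,\ch X)\simeq\Hom(\ch X,F)^*$, with no shift, for compact cuspidal $F$. It comes from Serre duality for smooth dg categories, as in \cite[Lemma 4.1]{Kel}; compare \cite{San}.

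The third is a positivity property of the grading within each cell. It comes from a separable algebra structure on the sum of the Duflo involutions. This algebra appears, in a further quotient, in the work of Mackaay, Mazorchuk, Miemietz, Tubbenhauer and Zhang \cite{MMMTZ}. Reeves \cite{Ree} uses its bimodules to calculate the trace of Frobenius for Weyl groups. We adapt these ideas and prove the form we need.

The last two ingredients together force the cuspidal part of $\Ch_W$ to be semisimple. This takes the place of cleanness.

\subsection{Further discussion}\label{intro further}
Our description of $\Ch_W$ is explicit except for one integer. Let $r$ be the number of simple objects of $\cZ(\cA_c)$ for the cell of $H_4$ with $a$-value $6$. We show that $|\Cusp(H_4)|=r-24$. Lusztig's conjecture that the $S$-matrix of this category is Malle's Fourier matrix \cite{Mal} predicts $r=74$. We do not prove this, and we make no claim about $S$-matrices. We also do not treat infinite Coxeter groups, for which \cite[Conjecture 1.7]{GHW} is stated as well.

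\section{Preliminaries on Hecke categories}

This section collects the facts about Soergel bimodules and traces that we will use. We abbreviate $\cH=\cH_W$ and $\Ch=\Ch_W$.

\subsection{Soergel bimodules and Rouquier complexes}
The indecomposable objects of $\cB$ are the shifts of the bimodules $B_w$, $w\in W$. Morphism spaces are finitely generated over $R$ acting on either side \cite{Soe}. By \cite{EW1}, the $B_w$ categorify the Kazhdan--Lusztig basis, and
\begin{equation}\label{soergel}
\hom(B_x,B_y(j))=0\ \text{ for } j<0,\qquad \hom(B_x,B_y)=\CC^{\delta_{xy}}.
\end{equation}

Let $\Delta_s=[B_s\to R(1)]$ and $\nabla_s=[R(-1)\to B_s]$, with $B_s$ in degree zero. Let $\Delta_w,\nabla_w$ be their products along reduced expressions. We use the following facts \cite{Rou,LW,ARV}.
\begin{enumerate}
\item[(R1)] If $\ell(xy)=\ell(x)+\ell(y)$, then $\Delta_x\Delta_y\simeq\Delta_{xy}$ and $\nabla_x\nabla_y\simeq\nabla_{xy}$. Moreover $\Delta_w^{-1}\simeq\nabla_{w^{-1}}$.
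\item[(R2)] $\Hom(\Delta_x,\nabla_y)$ is $R$ if $x=y$, and zero otherwise.
\item[(R3)] As $u$ runs over a lower set for the Bruhat order, the $B_u$, the $\Delta_u$ and the $\nabla_u$ generate the same thick subcategory. The cone of the generator $\Delta_w\to\nabla_w$ is built from the $\nabla_u$ with $u<w$.
\item[(R4)] As a complex of bimodules, $\Delta_w$ is quasi-isomorphic to a shift of the twisted bimodule $R_w$. The left and right actions $R\to H^0\End(\Delta_w)$ differ by $w$.
\end{enumerate}

\subsection{Rigidity and the Calabi-Yau structure}
We use the terminology of \cite{BN}, whose Section 3 applies over $\cV$ with the same proofs (see also \cite{HL}). In particular, a linear functor which preserves compact objects, between compactly generated modules over a rigid category, has a continuous linear right adjoint \cite[Lemma 3.5]{BN}. We denote right adjoints by a superscript $r$.

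\begin{prop}\label{CY}
The category $\cH$ is rigid, pivotal and Calabi-Yau. There is an equivalence $\Tr(\cH)\simeq\Ch$ taking the universal trace to $\ch$.
\end{prop}

\begin{proof}
Soergel bimodules are $R^W$-central and finitely generated projective on each side, and $R$ is a symmetric Frobenius algebra over $R^W$. So the left and right duals of $B$ are both identified with the same shift of $\Hom_{R^W}(B,R^W)$, which we denote by $B^\vee$. This is the standard pivotal structure on $\cB$. Since the unit is compact, $\cH$ is rigid and pivotal. By \cite[Proposition 3.13]{BN}, its trace and center are equivalent, with the universal trace left adjoint to $\hc$.

An $S^1$-invariant trace is an object of the limit, over Connes' cyclic category, of the categories $\Fun(\cH^{\ot(n+1)},\cV)$. The functors taking $\cB^{n+1}$ to complexes concentrated in cohomological degree zero form ordinary categories, and these are preserved by the cyclic structure maps. So it suffices to give a functor $\tau$ from $\cB$ to graded vector spaces, with natural isomorphisms $\tau(XY)\simeq\tau(YX)$ which are compatible with the product and unit and square to the identity. The pivotal structure provides these for $\tau=\Hom(1,-)$. The pairing $\tau(XY)=\Hom(X^\vee,Y)$ is the evaluation of a self-duality of $\cH$.
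\end{proof}

Let $\mu:\cH\ot\cH\to\cH$ be the product. By the Yoneda lemma, its right adjoint is the derived coend
\begin{equation}\label{casimir}
\mu^r(Y)=\int^{Z\in\cB}Z\boxtimes Z^\vee Y.
\end{equation}
Every bimodule functor $\cH\ot\cH\to\cH$ has the form $\mu_X(a\boxtimes b)=aXb$ for a unique $X\in\cH$. In these terms $\hc$ is precomposition with $\mu$, so that
$$\ch(X)=\mu_X\circ\mu^r.$$
Since $\hc$ is continuous and conservative, the objects $\ch(B_w)$ are compact generators of $\Ch$. For $X,Y\in\cB$, we obtain
\begin{equation}\label{trace formula}
\Hom(\ch X,\ch Y)=\int^{Z\in\cB}\Hom(XZ,ZY),
\end{equation}
with composition induced by the product in the variable $Z$; compare \cite{GHW} and \cite[Theorem 3.8.5]{GKRV}. In particular, {\em morphism complexes between character sheaves are connective}.

Let $\cH_I^\circ$ and $\Ch_I^\circ$ be the categories attached to $(W_I,\fh_I)$, and let $\Ch_I=\cZ(\cH_I)$. We have $\cH_I=\cH_I^\circ\ot\Mod\cO(\fz_I)$, and traces respect tensor products. So the Hochschild--Kostant--Rosenberg theorem gives
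\begin{equation}\label{kunneth}
\Ch_I\simeq\Ch_I^\circ\ot\Mod\Omega_I,\qquad \ch_I(X\boxtimes\cO(\fz_I))\simeq\ch_I^\circ(X)\boxtimes\Omega_I,
\end{equation}
equivariantly for linear automorphisms of $\fz_I$.

\subsection{Horizontal traces}\label{htr}
Let $\cC$ be an additive monoidal category, or more generally an additive bicategory. Consider the category with an object $\langle X\rangle$ for each $1$-endomorphism $X$, and with morphisms given by the ordinary coend $\int^Z\hom(XZ,ZY)$ \cite{BHLZ}. We write $\hTr(\cC)$ for its idempotent completion. By \eqref{trace formula}, $\hTr(\cB)$ is the homotopy category $\cT$ of summands of the objects $\ch(B)$. We need three elementary properties.
\begin{enumerate}
\item[(T1)] The horizontal trace of a full sub-bicategory is a full subcategory.
\item[(T2)] If $XY$ and $YX$ have duals, then $\langle XY\rangle\simeq\langle YX\rangle$.
\item[(T3)] If $\cC$ is pivotal and $f:XZ\to ZY$ factors through $U$, then the morphism it represents factors through $\langle UZ^\vee\rangle$.
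\end{enumerate}
The first is immediate. For the second, the identities of $XYX$ and $YXY$ represent morphisms in both directions. Their composites are represented by the identity of $UU$, for $U=XY$ or $YX$, and such a morphism has the inverse $UU^\vee\to1\to U^\vee U$. For the third, write the morphism as
$$\langle X\rangle\to\langle XZZ^\vee\rangle\to\langle ZYZ^\vee\rangle\simeq\langle YZ^\vee Z\rangle\to\langle Y\rangle.$$

\section{Induction and duality}

Here we construct parabolic induction, and prove a Mackey formula and a duality theorem for it.

\subsection{Induction}
Let $\iota_J:\cH_J\to\cH$ be the inclusion, and $\pi_J$ its $\cH_J$-bilinear right adjoint. Let $m:\cH\ot_{\cH_J}\cH\to\cH$ be the product. An object $Y\in\Ch_J$ defines a bimodule endofunctor $\tilde Y$ of $\cH\ot_{\cH_J}\cH$, with $\tilde Y(a\ot b)=a\hc_J(Y)\ot b$. For $F\in\Ch$, set
$$\Ind_J(Y)=m\circ\tilde Y\circ m^r\in\Ch,\qquad \Res_J(F)=\pi_J\circ F\circ\iota_J\in\Ch_J.$$
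These functors are adjoint, since
$$\Hom(m\tilde Ym^r,F)=\Hom(m\tilde Y,Fm)=\Hom(\iota_JY,F\iota_J)=\Hom(Y,\Res_JF).$$
We have $\hc_J\Res_J=\pi_J\hc$, and hence $\Ind_J\ch_J=\ch\iota_J$.

By (R1) and (R2), for $x,y\in W^J$ we have
\begin{equation}\label{orth}
\pi_J(\Delta_x^{-1}\nabla_y)=\begin{cases}1&x=y,\\0&x\neq y,\end{cases}
\end{equation}
since $\Hom(\Delta_z,\Delta_x^{-1}\nabla_y)=\Hom(\Delta_{xz},\nabla_y)$ for $z\in W_J$.

\begin{lemma}\label{filtration}
List the elements $x_1=e,x_2,\ldots$ of $W^J$ in order of nondecreasing length.

1) The identity of $\cH$ has a filtration by right $\cH_J$-linear functors with quotients $\nabla_{x_k}\pi_J(\Delta_{x_k}^{-1}-)$.

2) The object $m^r(1)$ has a filtration with quotients $\nabla_{x_k}\ot\Delta_{x_k}^{-1}$.

3) The object $\hc\Ind_J(Y)$ has a filtration, natural in $Y$, with quotients $\nabla_{x_k}\hc_J(Y)\Delta_{x_k}^{-1}$. The inclusion of the first step is induced by the unit $Y\to\Res_J\Ind_JY$.
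\end{lemma}

\begin{proof}
Let $\cF_k\subset\cH$ be generated by the $\nabla_{x_i}\cH_J$ with $i\leq k$. The union of the cosets $x_iW_J$ with $i\le k$ is a lower set, so $\cF_k$ is also generated by the $\Delta_{x_i}\cH_J$. Let $p_k\to\id$ be the colocalization onto $\cF_k$, which is continuous and right $\cH_J$-linear. By \eqref{orth}, $\nabla_{x_k}\cH_J$ is right orthogonal to $\cF_{k-1}$. Hence the cone of $p_{k-1}\to p_k$ takes values in $\nabla_{x_k}\cH_J$. The functor $\pi_J(\Delta_{x_k}^{-1}-)$ kills $\cF_{k-1}$ and $\cF_k^\perp$, and on $\nabla_{x_k}\cH_J$ it is inverse to multiplication by $\nabla_{x_k}$. This proves 1).

Tensor this filtration with $\cH$ over $\cH_J$. We find that every $\xi\in\cH\ot_{\cH_J}\cH$ has a filtration with quotients $\nabla_x\ot\phi_x(\xi)$, where $\phi_x$ is right adjoint to $b\mapsto\Delta_x\ot b$. The functor $\phi_xm^r$ is right adjoint to $b\mapsto\Delta_xb$, so $\phi_xm^r(1)=\Delta_x^{-1}$. This proves 2), and the first step is the unit $1\ot1\to m^r(1)$. Applying $m\tilde Y$ gives 3).
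\end{proof}

Call $M\in\cH$ {\em finite} if $H^*\Hom(B_w,M)$ is finite-dimensional for all $w$. By (R3), we may replace $B_w$ by $\Delta_w$ here.

\begin{cor}\label{compactness}
1) Finite objects of $\cH$ are compact.

2) The functors $\mu^r$ and $\hc$ preserve compact objects.

3) The functor $\Ind_J$ has a left adjoint, which preserves compact objects.
\end{cor}

\begin{proof}
Take $J=\emptyset$, so that $\cH_J=\Mod R$. Since finite-dimensional $R$-modules are perfect, 1) follows from the first part of the lemma.

The right adjoint of $\cH\ot\cH\to\cH\ot_{\cH_\emptyset}\cH$ takes $1\ot1$ to the perfect $R\ot R$-module $R$, and so preserves compact objects. By the second part of the lemma, $\mu^r(1)$ is compact. So $\mu^r$ and $\hc\ch$ preserve compact objects, which gives 2).

For general $J$, the lemma shows that $\cH_J$ is the right orthogonal of the $\Delta_u$ with $u\notin W_J$. Hence $\iota_J$ preserves limits, and by the third part of the lemma, so does $\hc\Ind_J$. Since $\hc$ is conservative and preserves limits, $\Ind_J$ preserves limits. It is also continuous, and 3) follows.
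\end{proof}

In particular, the morphism spaces of $\cT$ are finite-dimensional in each degree. So $\cT$ is a Krull--Schmidt category.

\subsection{The Mackey formula}
If $wJw^{-1}=I$, transport of structure along $w:\fh\to\fh$ gives equivalences $\cH_J\simeq\cH_I$ and $\Ch_J\simeq\Ch_I$. We denote both by $X\mapsto{}^wX$.

\begin{lemma}\label{conjugation}
Suppose $wJw^{-1}=I$, and either $w\in W^J$, or $J=S$ and $w=w_S$. Then conjugation by $\Delta_w$ restricts on $\cH_J$ to the monoidal functor $X\mapsto{}^wX$. Hence there is an isomorphism of functors
$$t_w:\Ind_J(Y)\xrightarrow{\ \sim\ }\Ind_I({}^wY).$$
If $x,y\in N_I$ and $\ell(xy)=\ell(x)+\ell(y)$, then $t_{xy}=t_xt_y$ on character sheaves.
\end{lemma}

\begin{proof}
For $s\in J$ and $s'=wsw^{-1}$, (R1) gives $\Delta_w\Delta_s\Delta_w^{-1}\simeq\Delta_{s'}$. Up to a scalar, there is a unique nonzero map $1(1)[-1]\to\Delta_s$, and its cone is $B_s$. So conjugation takes $B_s$ to $B_{s'}$. It therefore restricts to a monoidal functor between the ordinary categories of Soergel bimodules for $W_J$ and $W_I$, and it is determined by this restriction. Passing to the derived category of bimodules and using (R4), we identify the restriction with $B\mapsto R_wBR_w^{-1}={}^wB$.

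An inner automorphism acts on the center by a functor isomorphic to the identity, and this gives $t_w$. On $\ch(B)$, it is the composite
$$\ch(B)\simeq\ch(\Delta_wB\Delta_w^{-1})\simeq\ch({}^wB).$$
Here the first map is the trace isomorphism, and the second is determined by its effect on underlying bimodules. Both are compatible with $\Delta_x\Delta_y\simeq\Delta_{xy}$.
\end{proof}

\begin{lemma}\label{mackey}
Let $Y\in\Ch_J$ be cuspidal and $|I|\leq|J|$. Then $\hc_I\Res_I\Ind_J(Y)$ has a natural filtration with quotients $\hc_I({}^wY)$, where $w$ runs over the elements of $W^J$ with $wJw^{-1}=I$.
\end{lemma}

\begin{proof}
Set $M=\hc_JY$. By Lemma~\ref{filtration}, we must calculate $\pi_I(\nabla_wM\Delta_w^{-1})$ for $w\in W^J$. Write $w=ux$, where $u\in W_I$ and $x$ is minimal in $W_IwW_J$, so that lengths add. Then
$$\pi_I(\nabla_wM\Delta_w^{-1})=\nabla_u\,\pi_I(\nabla_xM\Delta_x^{-1})\,\Delta_u^{-1}.$$
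For $y\in W_I$, we have
$$\Hom(\Delta_y,\nabla_xM\Delta_x^{-1})=\Hom(\Delta_{yx},\nabla_xM).$$
By \eqref{orth}, this vanishes unless $yx=xz$ with $z\in W_J$, and then it equals $\Hom(\Delta_z,M)$. In that case $z$ lies in $W_J\cap x^{-1}W_Ix$, which is $W_K$ for $K=J\cap x^{-1}Ix$ \cite[Section 2.1]{GP}. As $Y$ is cuspidal, we get zero unless $K=J$.

If $K=J$, then $xJx^{-1}=I$, so $W_IxW_J=xW_J$ and $w=x$. The cone of $\Delta_x\to\nabla_x$ is built from $\nabla_v$ with $v\notin xW_J$, and $\Hom(\Delta_{yx},\nabla_vM)=0$ for these $v$. Therefore $\pi_I(\nabla_xM\Delta_x^{-1})=\Delta_xM\Delta_x^{-1}={}^xM$.
\end{proof}

\begin{prop}\label{res ind}
Let $C\in\Ch_I^\circ$ be compact and cuspidal, and let $Y=C\boxtimes\Omega_I\in\Ch_I$. The maps $t_w^{-1}$ induce an isomorphism
$$\bigoplus_{w\in N_I}{}^wY\xrightarrow{\ \sim\ }\Res_I\Ind_I(Y).$$
\end{prop}

\begin{proof}
Fix a Soergel bimodule $B\in\cH_I$, and set
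$$V=H^*\Hom(\ch_IB,\Res_I\Ind_IY),\qquad V_w=H^*\Hom(\ch_IB,{}^wY).$$
These are finite-dimensional in each bidegree. The ring $\cO=\cO(\fz_I)$ acts on both $B$ and $Y$, so they are $\cO\ot\cO$-modules. By \eqref{kunneth}, $V_w$ is free over $(\cO\ot\cO)/\fp_w$, where $\fp_w$ is the ideal of the graph of $w$. Since $N_I$ acts faithfully on $\fz_I$, the primes $\fp_w$ are pairwise incomparable.

Hence there is no nonzero map from $V_w$ to a module filtered by the $V_{w'}$ with $w'\neq w$. So the connecting maps of the filtration in Lemma~\ref{mackey} vanish. It follows that $V$ and $\bigoplus V_w$ have the same dimension in each bidegree, and that the map $V_e\to V$ induced by the unit is injective. Applying this to ${}^wY$ and using $t_w$, we see that each map $V_w\to V$ is injective. Their images are independent, as one sees by applying an element of $\bigcap_{w'\neq w}\fp_{w'}$ not in $\fp_w$. Thus $\bigoplus V_w\to V$ is bijective.
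\end{proof}

\subsection{Duality}

\begin{prop}\label{duality}
Let $X\in\cH$ be compact.

1) For $F\in\Ch$ with $\hc F$ finite, there is an isomorphism, natural in $F$,
$$\Hom(F,\ch X)\simeq\Hom(\ch X,F)^*.$$

2) For $F\in\Ch$ compact, $\Hom(F,\ch X)$ vanishes if and only if $\Hom(\ch X,F)$ does.
\end{prop}

\begin{proof}
By Corollary~\ref{compactness}, $\mu^r$ has a continuous bilinear right adjoint $\mu^{rr}$. Set $\omega=\mu^{rr}(1\boxtimes1)$. Then
\begin{equation}\label{left adjoint}
\Hom(F,\ch X)=\Hom(F,\mu_X\mu^r)=\Hom(F\mu^{rr},\mu_X)=\Hom(\hc(F)\omega,X).
\end{equation}
The same holds for noncompact $X$, so $F\mapsto\hc(F)\omega$ is left adjoint to $\ch$. Since $\ch$ is continuous, this left adjoint preserves compact objects.

Let $M\in\cH$ be finite. The $\cB$-module $Z\mapsto\Hom(Z^\vee,M)^*$ is finite, hence compact. Its monoidal dual $M'$ satisfies $\Hom(M',Z)=\Hom(Z,M)^*$ for compact $Z$. For compact $Y$, formula \eqref{casimir} and the Yoneda lemma give
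\begin{align*}
\Hom(Y,M\omega)&=\Hom(\mu^rY,M\boxtimes1)=\int_{Z}\Hom(Z,M)\ot\Hom(Y,Z)\\
&=\int_Z\Hom_\cV\big(\Hom(M',Z),\Hom(Y,Z)\big)=\Hom(Y,M').
\end{align*}
So $M\omega\simeq M'$, and we obtain
\begin{equation}\label{serre}
\Hom(M\omega,X)\simeq\Hom(X,M)^*,
\end{equation}
naturally in $M$. Together with \eqref{left adjoint}, this proves 1).

For 2), let $M=\hc F$, so that $M$ and $M\omega$ are compact. Let $K\in\cH_\emptyset$ be the Koszul resolution of the $R$-module $\CC$. Then $KM$ is finite, and \eqref{serre} gives $\Hom(KM\omega,X)\simeq\Hom(X,KM)^*$. The complexes $\Hom(KM\omega,X)$ and $\Hom(X,KM)$ are Koszul complexes of $\Hom(M\omega,X)$ and $\Hom(X,M)$, which have finitely generated cohomology over $R$. The assertion follows from the graded Nakayama lemma.
\end{proof}

\begin{lemma}\label{cuspidal finite}
If $\fh$ is essential and $F\in\Ch$ is compact and cuspidal, then $\hc F$ is finite.
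\end{lemma}

\begin{proof}
We show by induction on $\ell(w)$ that
$$V(w)=H^*\Hom(\ch\Delta_w,F)=H^*\Hom(\Delta_w,\hc F)$$
is finite-dimensional.

Let $s\in S$. If $\ell(sws)=\ell(w)$, then $\ch\Delta_w\simeq\ch\Delta_{sws}$ by (R1) and the trace property. If $\ell(sws)<\ell(w)$, then $\ch\Delta_w\simeq\ch(\Delta_{sws}\Delta_s^2)$. Since $\Delta_s^2$ is built from $1$ and $\Delta_s$, this object is built from $\ch\Delta_{sws}$ and $\ch\Delta_{sw}$, to which the inductive hypothesis applies.

Every element can be brought to one of minimal length in its conjugacy class by simple conjugations that never increase length \cite[Theorem 3.2.9]{GP}. So we may assume $w$ has minimal length. Then either $w$ lies in a proper $W_I$, or $\fh^w=0$ \cite[Section 3.1]{GP}. In the first case $V(w)=0$. In the second, note that the left and right actions of $R$ on the central object $\hc F$ are homotopic. By (R4), $V(w)$ is killed by $(1-w)\fh^*=\fh^*$. It is finitely generated over $R$, and hence finite-dimensional.
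\end{proof}

\section{Cells and character sheaves}\label{cells}

In this section, we prove part 3) of Theorem~\ref{main}, together with the positivity needed for part 2). We order the two-sided cells so that the summands of $XB_wY$ lie in cells less than or equal to the cell of $w$.

\subsection{Asymptotic categories}
Fix a cell $c$, with $a$-value $a$. Let $\bar\cB$ be the quotient of $\cB$ by the ideal of morphisms factoring through objects of cells $<c$. It is pivotal and Krull--Schmidt. The objects $B_x(j)$ with $x\in c$ span a full subcategory $\cC\subset\bar\cB$, closed under duals and under multiplication by $\bar\cB$ on either side.

Say $B_x(j)$ has {\em perverse degree} $-j$. By \eqref{soergel}, nonzero morphisms never raise perverse degree. So each $M\in\cC$ has a canonical split filtration $\tau_{\leq i}M$ by perverse degree. Let $\cP\subset\cC$ be the semisimple category of objects of perverse degree $-a$. We use the following known facts.

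\begin{enumerate}
\item[(C1)] For $x,y\in c$, the object $B_xB_y\in\cC$ has perverse degrees in $[-a,a]$. For $z\in c$ and $j\leq a$, the space $\hom(1,B_z(j))$ is zero unless $j=a$ and $z$ is a Duflo involution, and then it has dimension at most one. This follows from Soergel's Hom formula and properties P1, P4, P5 of \cite[Chapters 14, 15]{L14}.
\item[(C2)] For $X,Y\in\cP$, let $X\star Y=XY/\tau_{<-a}(XY)$. Then $(\cP,\star)$ is a multifusion category with unit $D=\bigoplus_d B_d(a)$, the sum over the Duflo involutions of $c$ \cite[Chapter 18]{L14}, \cite[Theorem 5.2]{EW2}. This is the asymptotic category $\cA_c$.
\item[(C3)] Let $\rho\in\fh^*$ be dominant regular. For $x,y\in c$, multiplication by $\rho^a$ between the factors of $B_xB_y$ induces an isomorphism from its part of perverse degree $-a$ to its part of perverse degree $a$ \cite[Theorem 1.2]{EW2}.
\end{enumerate}
(The product in \cite{EW2} uses the bottom perverse degree instead of the top. The duality of Soergel bimodules exchanges the two conventions.) By (C1), for objects of $\cP$ we have
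\begin{equation}\label{star}
\hom(X_1\cdots X_k,Y)=\hom(X_1\star\cdots\star X_k,Y).
\end{equation}

\subsection{The Duflo algebra}
The unit constraints of $\cA_c$ give maps $l_X:DX\to X$ and $r_X:XD\to X$, natural in $X\in\cP$. By \eqref{star}, the map $\nu=l_D=r_D$ is an associative product on $D$, and $l_X,r_X$ are commuting associative actions.

\begin{prop}\label{duflo}
The algebra $D\in\bar\cB$ is unital and separable. Let $\cD$ be the monoidal category of $D$-bimodules in $\bar\cB$.

1) Every object of $\cD$ is a direct sum of shifts of the bimodules $(X,l_X,r_X)$ with $X\in\cP$.

2) These bimodules form a full monoidal subcategory of $\cD$ equivalent to $\cA_c$.
\end{prop}

\begin{proof}
We first construct the unit. Choose $\eta_d$ spanning $\hom(1,B_d(a))$, and let $\eta=\sum\eta_d:1\to D$. Let $X\in\cP$ be simple. Since $XX^\vee$ has perverse degrees in $[-a,a]$, (C1) shows that the coevaluation $1\to XX^\vee$ factors through $\eta$. By adjunction, $\id_X=g\circ(\eta X)$ for some $g:DX\to X$. By \eqref{star}, $g$ is a multiple of $l_X$. So $l_X\circ(\eta X)$ is a nonzero scalar.

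For $X=B_d(a)$, only $\eta_d$ contributes to this scalar. So we may rescale the $\eta_d$ to achieve $\nu\circ(\eta D)=\id_D$. Then $\nu\circ(\eta\eta)=\eta$. As the $\eta_d$ are nonzero and $\nu\circ(D\eta)$ is a scalar on each summand of $D$, we also get $\nu\circ(D\eta)=\id_D$. The maps $l_X,r_X$ are associative and are split epimorphisms, so they are unital too.

Now let $M$ be a bimodule. It is a retract of $DM$, so it lies in $\cC$. By (C1), $D\tau_{\leq i}M$ and $(\tau_{\leq i}M)D$ have perverse degrees $\leq i$. Hence the $\tau_{\leq i}M$ are sub-bimodules. Each subquotient is a shift of some $X\in\cP$. Any action $DX\to X$ has the form $g\circ l_X$ by \eqref{star}, and unitality forces $g=\id$. The same holds on the right. So the subquotients carry the standard actions.

Apply this to $M=DD$. Multiplication by $\rho^a$ between the factors is a map of $D$-bimodules. By (C3), the composite of bimodule maps
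$$\tau_{\leq-3a}(DD)\longrightarrow DD\xrightarrow{\ \rho^a\ }DD(2a)\xrightarrow{\ \nu\ }D(2a)$$
is invertible. So there is a bimodule map $\delta:D(2a)\to DD$ with $\nu\rho^a\delta=\id$. Then $\rho^a\delta$ splits $\nu$, and $D$ is separable. In particular, relative tensor products over $D$ exist. Moreover, a filtration of bimodules which splits in $\bar\cB$ also splits in $\cD$. This proves 1).

For 2), all morphisms in $\cP$ are bimodule maps, so it remains to compare the products. Let $X,Y\in\cP$. Apply $X\ot_D-\ot_DY$ to the split monomorphisms $\rho^a\delta$ and $\delta$. We find that $X\ot_DY$ and $(X\ot_DY)(2a)$ are both retracts of $XY$, which has perverse degrees in $[-3a,-a]$. Hence $X\ot_DY$ has perverse degree $-a$. So the quotient map $XY\to X\ot_DY$ factors through $X\star Y$. Conversely, $XY\to X\star Y$ is $D$-balanced by the triangle axiom, so it factors through $X\ot_DY$. Thus the two quotients of $XY$ agree. Their associativity constraints agree since both are induced from that of $\bar\cB$.
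\end{proof}

\subsection{Classification}
Let $A$ be a character sheaf. There is a unique minimal cell containing an element $x$ such that $A$ is a summand of a shift of $\ch(B_x)$. We call it the {\em cell of $A$}.

To see uniqueness, suppose $A$ occurs in both $\ch(B_x)$ and $\ch(B_y)$. Up to shifts, $\id_A$ then factors through a morphism represented by some $f:U_1=B_xZ\to ZB_y=U_2$. Any such $f$ factors through $U_2U_1^\vee U_1$. By (T3) and the Krull--Schmidt property, $A$ occurs in some $\ch(B_z)$ with the cell of $z$ less than or equal to those of both $x$ and $y$.

Let $\cT_{<c}$ be the ideal of morphisms in $\cT$ which factor through sums of character sheaves of cells $<c$.

\begin{theorem}\label{classification}
The character sheaves of cell $c$, up to shift, are in bijection with the simple objects of $\cZ(\cA_c)$. One can choose representatives so that, in the quotient $\cT/\cT_{<c}$, we have
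$$\hom(A,A'(j))=0\ \text{ for } j<0,\qquad \hom(A,A')=\CC^{\delta_{AA'}}.$$
\end{theorem}

\begin{proof}
By (T3) and the right exactness of coends, $\cT/\cT_{<c}=\hTr(\bar\cB)$. Let $\cT_c$ be its full subcategory of summands of the $\langle X\rangle$ with $X\in\cC$. The indecomposable objects of $\cT_c$ are the character sheaves of cell $c$.

Consider the bicategory whose objects are the algebras $1$ and $D$ in $\bar\cB$, and whose $1$-morphisms are bimodules. By (T1), its horizontal trace contains both $\hTr(\bar\cB)$ and $\hTr(\cD)$. All objects of $\cD$ have duals, by Proposition~\ref{duflo} and (C2). Any $X\in\cP$, viewed in $\bar\cB$, is the composite $X\ot_DD$ of a right module and a left module. The composite in the other order is the bimodule $DX$. So (T2) gives $\langle X\rangle_{\bar\cB}\simeq\langle DX\rangle_\cD$. Conversely, by separability, the bimodule $X$ is a retract of $DX$. Hence $\cT_c\simeq\hTr(\cD)$.

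For $X,Y\in\cP$, the space $\hom(\langle X\rangle,\langle Y\rangle(j))$ in $\hTr(\cD)$ is a quotient of
$$\bigoplus_{Z\in\Irr\cA_c}\hom_\cD\big(X\star Z,(Z\star Y)(j)\big).$$
It vanishes for $j<0$. For $j=0$, only morphisms of degree zero contribute to the relations in the coend, so we get the morphism space of $\hTr(\cA_c)$.

Finally, the category $\cZ(\cA_c)$ is semisimple \cite[Section 9.3]{EGNO}, and is monadic over $\cA_c$ with monad $Y\mapsto\bigoplus_Z Z\star Y\star Z^\vee$. The objects $\langle X\rangle\in\hTr(\cA_c)$ form its category of free modules. Every module is a summand of a free one, so $\hTr(\cA_c)\simeq\cZ(\cA_c)$. The theorem follows.
\end{proof}

\section{Block decomposition}

We now prove part 2) of Theorem~\ref{main}, up to a twist that will be removed in the next section. The key statement is the following.

\begin{theorem}\label{splitting}
Suppose $\fh$ is essential. Let $\cI\subset\Ch$ be generated by the $\ch(\cH_I)$ with $I\subsetneq S$. Then there is an orthogonal decomposition
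$$\Ch\simeq\cI\oplus\bigoplus_{C\in\Cusp(W)}\cV,$$
in which $C$ corresponds to the unit of its copy of $\cV$.
\end{theorem}

The proof is by induction on $|S|$, and the case $S=\emptyset$ is trivial. It will be completed in Section~\ref{cuspidal block}.

\subsection{An averaging lemma}
Let $N$ be a finite group acting on an augmented bigraded algebra $\Omega$. For a $2$-cocycle $\kappa$, write $\CC_\kappa[N]$ for the twisted group algebra and $\Omega\rtimes_\kappa N$ for the twisted smash product.

\begin{lemma}\label{averaging}
Let $P$ be an object of a dg category, and $f:\Omega\to E=\End(P)$ a morphism of dg algebras. Suppose given a homomorphism $\CC_\kappa[N]\to H^0(E)$, $w\mapsto T_w$, of internal degree zero. Suppose each $T_w$ underlies an isomorphism $f\simeq f\circ w$ of functors from the one-object dg category $\Omega$. Then $f$ and the $T_w$ extend to a morphism $\Omega\rtimes_\kappa N\to E$ in the homotopy category of dg algebras.
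\end{lemma}

\begin{proof}
Since $\CC_\kappa[N]$ is semisimple, splitting idempotents gives $P\simeq\bigoplus_\chi\chi\ot P_\chi$, the sum over its simple modules. So we may choose a model of $E$ in which the $T_w$ come from a strict homomorphism $\CC_\kappa[N]\to E$.

Let $\fg$ be the part of internal degree zero of the convolution dg algebra
$$\prod_{k\geq1}\Hom(\Omega_+[1]^{\ot k},E),$$
where $\Omega_+$ is the augmentation ideal. It is complete for the filtration by $k$. The $A_\infty$-morphisms $\Omega\to E$ are the Maurer--Cartan elements of $\fg$, and their homotopy classes are the orbits of the gauge group $U=1+\fg^0$. The group $N$ acts on $\fg$ through its action on $\Omega$ and conjugation by the $T_w$. Our hypothesis says that the orbit of the element $\alpha$ representing $f$ is $N$-stable.

So the stabilizer of $\alpha$ in $U\rtimes N$ is an extension of $N$ by $U_\alpha=1+Z^0(\fg,d_\alpha)$, where $d_\alpha=d+[\alpha,-]$. Both $U$ and $U_\alpha$ are complete for filtrations whose quotients are $\CC$-vector spaces, and $H^1(N,-)$ and $H^2(N,-)$ vanish on these. By successive approximation, the extension splits, and the resulting section $N\to U\rtimes N$ is $U$-conjugate to the standard one. Thus the orbit of $\alpha$ contains an $N$-fixed point.

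Such a point is an $N$-equivariant dg algebra map $\tilde\Omega\to E$ from the cobar-bar resolution of $\Omega$. It extends to $\tilde\Omega\rtimes_\kappa N$.
\end{proof}

\subsection{Induced blocks}
Suppose Theorem~\ref{splitting} holds for $W_I$, and let $C$ represent an element of $\Cusp(W_I)$. Set
$$Y_C=C\boxtimes\Omega_I\in\Ch_I,\qquad P_C=\Ind_I(Y_C)\in\Ch.$$
By \eqref{kunneth}, $Y_C$ is the free generator of an orthogonal summand $\Mod\Omega_I$ of $\Ch_I$. Also, $P_C$ is a summand of $\ch(B)$ for a Soergel bimodule $B\in\cH_I$.

Call two pairs $(J,C')$ and $(I,C)$ {\em conjugate} if there is $w\in W^J$ such that $wJw^{-1}=I$ and ${}^wC'$ is a shift of $C$. In that case $P_{C'}$ is a shift of $P_C$, by Lemma~\ref{conjugation}. Let $N_C\subset N_I$ be the stabilizer of $C$ up to shift. Since $N_C$ is finite, in fact ${}^wC\simeq C$ for $w\in N_C$. Choose such isomorphisms, let $\epsilon_w:{}^wY_C\to Y_C$ be the induced ones, and set
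\begin{equation}\label{Tw}
T_w=\Ind_I(\epsilon_w)\circ t_w\in H^0\End(P_C).
\end{equation}

\begin{prop}\label{induced blocks}
1) The $T_w$ span a twisted group algebra $\CC_\kappa[N_C]$. There is an equivalence $\End(P_C)\simeq\Omega_I\rtimes_\kappa N_C$ of dg algebras under $\Omega_I$.

2) Suppose Theorem~\ref{splitting} also holds for $W_J$, and $(J,C')$ is not conjugate to $(I,C)$. Then $P_C$ and $P_{C'}$ are orthogonal.
\end{prop}

\begin{proof}
Let $f:\Omega_I=\End(Y_C)\to\End(P_C)$ be the map given by $\Ind_I$. Since $t_w$ is an isomorphism of functors, $T_w$ underlies an isomorphism $f\simeq f\circ w$. By Proposition~\ref{res ind},
$$H^*\End(P_C)=\bigoplus_{w\in N_I}H^*\Hom(Y_C,{}^wY_C)=\bigoplus_{w\in N_C}T_w^{-1}\,\Omega_I.$$
So the $T_w$ form a basis of the part of bidegree $(0,0)$. The relation $T_wg=w(g)T_w$ holds for $g\in\cO(\fz_I)$. As $N_I$ acts faithfully on $\fz_I$, this forces $T_xT_y\in\CC^\times T_{xy}$. Lemma~\ref{averaging} now gives a morphism $\Omega_I\rtimes_\kappa N_C\to\End(P_C)$, and it is bijective on cohomology.

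For 2), we may assume $|I|\leq|J|$. Suppose first that no $w\in W^J$ carries $J$ to $I$. By Lemma~\ref{mackey}, $\Hom(\ch B,P_{C'})=0$ for all Soergel bimodules $B\in\cH_I$. By Proposition~\ref{duality}, also $\Hom(P_{C'},\ch B)=0$, and we are done. Otherwise, we may conjugate so that $J=I$, and apply Proposition~\ref{res ind} to both $C$ and $C'$.
\end{proof}

\subsection{The cuspidal block}\label{cuspidal block}

\begin{proof}[Proof of Theorem~\ref{splitting}]
Assume the theorem for all proper parabolic subgroups. We first split off $\cI$, and then show that its complement is semisimple.

\medskip
{\em Step 1.} Let $Q$ be the sum of the $P_C$ over the conjugacy classes of pairs $(I,C)$ with $I\neq S$. It is a finite sum, by Theorem~\ref{classification}. By the inductive hypothesis, $\Ch_I$ is generated by the $Y_C$ and the $\ch_I(\cH_K)$ with $K\subsetneq I$. So $Q$ is a compact generator of $\cI$.

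Let $G\in\Ch$ be compact. By Corollary~\ref{compactness}, $\Hom(G,P_C)=\Hom(L,Y_C)$ for a compact object $L\in\Ch_I$. This is a perfect $\Omega_I$-module. Every module $M$ over $E=\Omega_I\rtimes_\kappa N_C$ is a retract of $E\ot_{\Omega_I}M$, so $\Hom(G,P_C)$ is also perfect over $E$. By Proposition~\ref{induced blocks}, $\Hom(G,Q)$ is therefore perfect over $\End(Q)$. Hence there is a triangle
$$G'\to G\to G''$$
with $G''\in\cI$ compact and $\Hom(G',Q)=0$.

Thus $\Hom(G',\ch X)=0$ for all compact $X\in\cH_I$ and $I\neq S$. By Proposition~\ref{duality}, $G'$ is cuspidal. So $\Hom(G'',G')=0$ and the triangle splits. By the same proposition, compact cuspidal objects are orthogonal to $\cI$ on both sides. Therefore $\Ch$ is the orthogonal sum of $\cI$ and the category generated by the cuspidal character sheaves.

\medskip
{\em Step 2.} It remains to prove that each cuspidal character sheaf $A$ has $\End(A)=\CC$, and is orthogonal to every character sheaf that is not a shift of $A$. We argue by induction on the cell $c$ of $A$.

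Write $\ch(\bigoplus_{x\in c}B_x)=P\oplus P'$, where
$$P=\bigoplus_iA_i(n_i)$$
collects the cuspidal summands of cell $c$. The $A_i$ are representatives as in Theorem~\ref{classification}, possibly repeated, and every cuspidal character sheaf of cell $c$ occurs among them up to shift.

Let $F$ be a finite sum of cuspidal character sheaves whose cells are not $<c$. By Step 1 and the induction on $c$, it is orthogonal to all character sheaves of cells $<c$, and to $P'$. So Lemma~\ref{cuspidal finite} and Proposition~\ref{duality} give an isomorphism, natural in $F$, of complexes with finite-dimensional cohomology
\begin{equation}\label{frobenius}
\Hom(F,P)\simeq\Hom(P,F)^*.
\end{equation}
Since $\Hom(F,P)$ and $\Hom(P,F)$ are connective, both are concentrated in cohomological degree zero.

Let $p_{ij}(v)$ be the graded dimension of $\Hom(A_i,A_j)$. No nonzero element of this space lies in $\cT_{<c}$. By Theorem~\ref{classification}, $p_{ij}\in\mathbb N[v]$, with constant term $1$ if $A_i=A_j$ and $0$ otherwise. Taking $F=A_i$ in \eqref{frobenius} gives
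$$\sum_jv^{-n_j}p_{ij}(v)=\sum_jv^{-n_j}p_{ji}(v^{-1}).$$
At $v=1$, this says $\sum_jp_{ij}(1)=\sum_jp_{ji}(1)$ for every $i$. Now differentiate at $v=1$ and sum over $i$. We obtain
$$2\sum_{i,j}p_{ij}'(1)=\sum_jn_j\Big(\sum_ip_{ij}(1)-\sum_ip_{ji}(1)\Big)=0.$$
Hence all $p_{ij}$ are constant. So $\End(A_i)=\CC$, and distinct $A_i$ are orthogonal.

Finally, let $F$ be a cuspidal character sheaf whose cell is not $\leq c$. By naturality, \eqref{frobenius} comes from a pairing of the form $(f,g)\mapsto t(f\circ g)$, where $t$ is a linear form on $\End(P)$. If $F$ were not orthogonal to $P$, some composite $A_i\to F\to A_j$ would be nonzero, hence invertible up to shift. Then $F$ would be a shift of $A_i$, which is impossible.
\end{proof}

\begin{theorem}\label{blocks}
For any $\fh$, there is an equivalence
$$\Ch_W\simeq\bigoplus_{(I,C)}\Mod(\Omega_I\rtimes_\kappa N_C),$$
where the sum is over conjugacy classes of pairs, and $P_C$ corresponds to the free module. Up to shift, the character sheaves in the block of $(I,C)$ correspond to the simple $\CC_\kappa[N_C]$-modules.
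\end{theorem}

\begin{proof}
By Theorem~\ref{splitting} and \eqref{kunneth}, the compact objects $P_C$ generate $\Ch$. So the first assertion follows from Proposition~\ref{induced blocks}.

The indecomposable summands of $P_C$ are character sheaves, and correspond to the simple $\CC_\kappa[N_C]$-modules. Conversely, let $A$ be a character sheaf in this block. The module $\Hom(P_C,A)$ is connective. Choose a map $P\to A$ from a sum of shifts of $P_C$ which is surjective on $H^0\Hom(P_C,-)$. Its fiber $F$ is a connective module, so it is built under colimits from shifts of $P_C$. Since $A$ is compact and $\Hom(A,P_C)$ is connective, $H^1\Hom(A,F)=0$. So $A$ is a summand of $P$, and hence of a shift of $P_C$.
\end{proof}

\section{Cuspidal character sheaves}

So far all arguments have been uniform. We now use the classification of finite Coxeter groups to remove the twist and count the blocks.

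Set $n(W)=|\Cusp(W)|$. The categories $\Ch_W$ and the decomposition of Theorem~\ref{splitting} are compatible with products. So $n$ is multiplicative, and we may assume $W$ is irreducible.

\begin{theorem}\label{untwist}
1) If $C\in\Cusp(W_I)$, then $(I,C)$ is conjugate to no other pair. The group $N_C=N_I$ is a Coxeter group, and the cocycle $\kappa$ is a coboundary.

2) We have $n(A_l)=0$ for $l\geq1$. We have $n(B_l)=1$ if $l=k^2+k$ and $n(D_l)=1$ if $l=4k^2$, and these vanish for other $l$. The remaining values are as follows, where $r$ is the integer of Section~\ref{intro further}.
$$
\begin{array}{c|ccccccc}
W&E_6&E_7&E_8&F_4&I_2(m)&H_3&H_4\\ \hline
n(W)&2&2&13&7&\lfloor(m-2)^2/4\rfloor&2&r-24
\end{array}
$$
\end{theorem}

\begin{proof}
We prove both parts together by induction on the rank.

\medskip
{\em Part 1).} The case $I=S$ is trivial, so let $I\neq S$. By induction, $I$ has no component of type $A$. Inspecting Coxeter graphs, we see that $I$ is empty or of one of the types
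$$B_{k^2+k},\quad D_{4k^2},\quad E_6,\quad E_7,\quad I_2(5),\quad H_3,$$
and that it is the only subset of $S$ of its type. Hence $w_J$ normalizes $I$ for every $J\supset I$. Under this hypothesis, $N_I$ is a Coxeter group with generators $\sigma_s=w_{I\cup\{s\}}w_I$ for $s\notin I$, and lengths in $W$ add along its reduced expressions (\cite[5.9]{L76}, \cite[25.1]{L14}).

The group $N_I$ acts on $\fh_I$, and hence on $\Ch_I^\circ$, through a group $\Gamma$ of diagram automorphisms. We claim that $\Gamma$ fixes each element of $\Cusp(W_I)$. In types $B$ and $D$ there is only one element. For $I$ empty or of type $E_7$ or $H_3$, the group $\Gamma$ is trivial. In types $E_6$ and $I_2(5)$, the only nontrivial diagram automorphism is $-w_I$. Transport along $w_I$ fixes isomorphism classes, by Lemma~\ref{conjugation}. So does transport along $-1$: on Soergel bimodules it is monoidally isomorphic to the identity, via $b\mapsto(\sqrt{-1})^{\deg b}\,b$, and so it fixes the objects of $\hTr(\cB)$ up to isomorphism. This proves the claim. Thus $N_C=N_I$, and $(I,C)$ is conjugate to no other pair.

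Since $\Gamma$ is a subgroup of the symmetric group on three letters, $H^2(\Gamma,\CC^\times)=0$. So we may choose the isomorphisms in \eqref{Tw} to satisfy $\epsilon_{xy}=\epsilon_x\circ{}^x\epsilon_y$. By Lemma~\ref{conjugation}, we then have $T_xT_y=T_{xy}$ whenever lengths add. In particular, the $T_{\sigma_s}$ satisfy the braid relations of $N_I$.

Each $T_{\sigma_s}^2$ is a nonzero scalar. Two generators joined by a braid relation of odd length are conjugate, so their scalars are equal. We may therefore rescale the $T_{\sigma_s}$ to be involutions while keeping the braid relations. This trivializes $\kappa$.

\medskip
{\em Part 2).} By part 1) and Theorems~\ref{classification} and \ref{blocks},
\begin{equation}\label{count}
\sum_c|\Irr\cZ(\cA_c)|=\sum_{I\subset S}n(W_I)\,|\Irr N_I|.
\end{equation}

For a Weyl group, the left side is the number of unipotent characters of the split adjoint group over $\mathbb F_q$ \cite{L15b}. That number is given by the right side with $n$ replaced by the number of cuspidal unipotent characters \cite{L84}. By induction, the two functions agree. The values stated are Lusztig's.

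For $I_2(m)$, two cells contribute one each to the left side. The remaining cell contributes $k^2$ if $m=2k+1$, and $k^2-k+2$ if $m=2k$ \cite{RT}. Subtracting $|\Irr W|$, which is $k+2$ or $k+3$ respectively, gives $k^2-k$ or $(k-1)^2$. In particular, $n(I_2(5))=2$.

In type $H$, we use that $\cZ(\cA_c)$ is the center of any diagonal fusion component of $\cA_c$, and the ranks of these components listed in \cite{MMMTZ,RT}. By the classification in \cite{Ost}, a fusion category of rank two has a center of rank four.

For $H_3$, four cells have rank one and three have rank two. So \eqref{count} reads
$$16=10+2\cdot2+n(H_3).$$
For $H_4$, six cells have rank one, six have rank two, and the remaining cell is the one with $a$-value $6$. The group $N_{I_2(5)}$ is dihedral of order $20$ \cite{How}, with $8$ irreducible representations, and $N_{H_3}$ has order two. So \eqref{count} reads
$$30+r=34+2\cdot8+2\cdot2+n(H_4).$$
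This gives the last two entries of the table.
\end{proof}

This completes the proof of Theorem~\ref{main}. Corollary~\ref{formal cor} is the case $I=\emptyset$, since $P_C=\ch(1)$ there, and \eqref{trace formula} identifies $\End(\ch 1)$ with the Hochschild chains of $\cB$.

\end{document}
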